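\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\bbz}{\mathbb{Z}}
\newcommand{\bbq}{\mathbb{Q}}
\newcommand{\bbr}{\mathbb{R}}
\newcommand{\bbc}{\mathbb{C}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fp}{\mathfrak{p}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rmk}[theorem]{Remark}

\begin{document}

\title[A subexponential bound for integral points on twists]{A subexponential bound for the number of integral points on twists of elliptic curves}
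\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count integral points on the quadratic, quartic and sextic twists of a fixed elliptic curve over $\bbq$. For every $\epsilon>0$ and every $r$, we prove that all but finitely many twists of Mordell-Weil rank $r$ have $\ll_\epsilon(1+\epsilon)^r$ integral points. The implied constant does not depend on the curve. The proof replaces spherical codes by the geometry of the Zariski closure of a sequence of tuples of integral points. It uses the Hodge index theorem, discrete Gaussian measures, jet differentials, and Faltings' theorem. We give applications to Mordell's equation and to cubic Thue equations.
\end{abstract}

\maketitle

\section{Introduction}

Consider a Weierstrass equation
\[E:y^2=x^3+Ax+B,\quad A,B\in\bbz,\]
with discriminant $\Delta\neq0$. It has finitely many integral solutions by Siegel's theorem \cite{Sie29}, and one would like to know what governs their number. For quasi-minimal equations, Lang \cite{Lan78} conjectured a bound $|E(\bbz)|\ll C^r$, where $r$ is the rank of $E/\bbq$ and $C$ is absolute. This is known when the $j$-invariant has boundedly many primes in its denominator, by Silverman \cite{Sil87a}, and when the Szpiro ratio is bounded, by Hindry and Silverman \cite{HS88}. Amoyal \cite{Amo26} has recently added further families. Helfgott and Venkatesh \cite{HV06} obtained the base $1.34$ for all curves, at the cost of a factor exponential in the number of primes dividing $\Delta$.

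The most studied case is that of twists. Fix $n\in\{2,4,6\}$, where we require $B=0$ if $n=4$ and $A=0$ if $n=6$. For an $n$-th power free integer $D\neq0$, put
\[E_D:y^2=x^3+D^{4/n}Ax+D^{6/n}B.\]
For $n=2$, the base $C$ was made explicit by Gross and Silverman \cite{GS95}, and lowered to about $25$ by Chi, Lai and Tan \cite{CLT05}. Chan \cite{Cha22} reached $3.8$ for the congruent number curves, and Choi \cite{Cho25} reached $4$ for all sufficiently large quadratic twists of any curve. For results on average over $D$, see \cite{BC24,Cho26}.

These bounds come from a gap principle, which makes the integral points of similar height into a spherical code. Spherical codes with a fixed acute angle can be exponentially large, so such an argument leaves a base $C>1$. One does not expect exponential growth to be the truth. For stably integral points, Abramovich \cite{Abr97} deduced from the Lang-Vojta conjecture a bound that does not involve the rank at all. We prove unconditionally that, in any family of twists, the growth is subexponential once finitely many twists of each rank are removed.

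\begin{theorem}\label{main}
For every $\epsilon>0$ there is a constant $C(\epsilon)$ with the following property. Let $E$ and $n$ be as above, and let $r\geq0$. Then there is a constant $D_0=D_0(A,B,r,\epsilon)$ such that
\[|E_D(\bbz)|\leq C(\epsilon)(1+\epsilon)^r\quad\text{whenever}\quad\rank(E_D/\bbq)=r\text{ and }|D|\geq D_0.\]
\end{theorem}

\begin{rmk}
The constant $C(\epsilon)$ is the same for all families, and nothing is assumed about the number of prime factors of $D$. On the other hand, $D_0$ is ineffective and depends on $r$. We have not been able to remove this dependence. Thus Theorem~\ref{main} does not contain the bound $4^r$ of \cite{Cho25}, whose threshold is independent of $r$, and it does not prove Lang's conjecture for any new curves.
\end{rmk}

Sextic twists give bounds for two classical equations.

\begin{corollary}
Let $\epsilon>0$ and $r\geq0$.
\begin{enumerate}
\item For all but finitely many sixth power free $k$ such that $y^2=x^3+k$ has rank $r$, this equation has $\ll_\epsilon(1+\epsilon)^r$ integral solutions.
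\item Let $F$ be an integral binary cubic form with discriminant $\Delta_F\neq0$. For all but finitely many cubefree $m$ such that $y^2=x^3-432\Delta_Fm^2$ has rank $r$, the equation $F(x,y)=m$ has $\ll_\epsilon(1+\epsilon)^r$ integral solutions.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), take $n=6$ and $B=1$. For (2), the covariants $\mathcal H,\mathcal G$ of $F$ satisfy $4\mathcal H^3=\mathcal G^2+27\Delta_FF^2$. Hence $(4\mathcal H,4\mathcal G)$ maps solutions to integral points, with fibers of size at most $6$. Now take $n=6$, $B=-432\Delta_F$ and $D=m^2$.
\end{proof}

For quadratic twists there is also a statement in which the rank does not appear.

\begin{corollary}
Let $n=2$, $\epsilon>0$ and $s\geq1$. For all but finitely many squarefree $D$ with $s$ prime factors, $|E_D(\bbz)|\ll_{A,B,\epsilon}(1+\epsilon)^s$.
\end{corollary}
\begin{proof}
By $2$-descent, $\rank(E_D/\bbq)\leq2s+O_{A,B}(1)$. Apply Theorem~\ref{main}, with a smaller $\epsilon$, to each of these finitely many ranks.
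\end{proof}

We outline the proof of Theorem~\ref{main}. Suppose that infinitely many twists of rank $r$ have many integral points. Roth's method shows that their heights fall into $O(r+1)$ scales (Section~\ref{sec:scales}). Along a subsequence, the points of one scale satisfy fixed linear relations, so they define a sequence of points in a power of $E$. Let $V$ be its Zariski closure. Integrality implies that a certain effective divisor $N$ on a blow-up of $V$ is not big (Section~\ref{sec:config}). There are then two cases.

If $V$ is a curve, then by Faltings' theorem it is a cyclic cover, of degree at most $6$, of a curve of genus at most $1$. We show that the points satisfy one differential equation of bounded order and degree, which gives a bound polynomial in $r$ (Section~\ref{sec:curves}).

If $\dim V\geq2$, we pass to a surface (Section~\ref{sec:surface}). Each integral point corresponds to a fiber of a map from this surface to $E$. Since $N$ is not big, these fibers have to share most of their components. But if there are exponentially many fibers, the Hodge index theorem and a Gaussian measure on the Mordell-Weil lattice show that the shared components are negligible (Section~\ref{sec:higher}). This is the main new step.

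Several ideas come from elsewhere. The study of the Zariski closure of tuples of points goes back to Caporaso, Harris and Mazur \cite{CHM97} and to \cite{Abr97}, where the conjectures of Lang and Vojta are applied to it. The logarithmic dependence on the degree in Roth's method is classical; see \cite{BP88}. The interpolation in Section~\ref{sec:curves} adapts the ``hidden derivative'' method of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ26} for decoding Reed-Solomon codes, and is close in spirit to Demailly's count of jet differentials \cite{Dem11}. The inequality behind Section~\ref{sec:gauss} is due to Regev and Stephens-Davidowitz \cite{RS17}.

\section{Notations}

We fix $E$, $n$ and $0<\epsilon<1$. The group $\mu_n$ acts on $E$ by $[\zeta](x,y)=(\zeta^{-2}x,\zeta^{-3}y)$. For each $D$ choose $\delta$ with $\delta^n=D$, and regard $E_D(\bbq)$ as a subgroup of $E(\overline\bbq)$ through $(x,y)\mapsto(x/\delta^2,y/\delta^3)$. Then
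\begin{equation}\label{galois}
\sigma P=[\sigma\delta/\delta]P,\qquad P\in E_D(\bbq),\quad\sigma\in\mathrm{Gal}(\overline\bbq/\bbq).
\end{equation}
Coordinates and heights are always taken on $E$. We write $h(P)$ for the absolute logarithmic height of $x(P)$, and $\hat h=h+O_{A,B}(1)$ for the canonical height. For a place $\fp$ of $\overline\bbq$, with $|\cdot|_\fp$ extending a standard absolute value of $\bbq$, put
\[\lambda_\fp(P)=\tfrac12\log\max\{1,|x(P)|_\fp\},\qquad\lambda_\fp(O)=\infty.\]
On $E_D(\bbq)$ all archimedean places give the same function $\lambda_\infty$. Up to $O_{A,B}(1)$, it is minus the logarithm of the distance to $O$ in $E(\bbc)$.

Inequalities, minima and maxima of divisors are taken coefficientwise, and $a_+=\max\{a,0\}$. We write $\Ex$ for expectation. Each section says what its implied constants may depend on.

\section{Preliminary lemmas}

At a prime dividing $D$, an integral point is no closer to $O$ than every rational point is to $E[6]$. The first lemma makes this precise.

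\begin{lemma}\label{local}
Let $\fp$ lie over the prime $p$, and let $a=\ord_pD$.
\begin{enumerate}
\item If $P\in E_D(\bbz)$, then $\lambda_\fp(P)\leq\frac an\log p$.
\item If $p\nmid6\Delta$ and $a>0$, there is a homomorphism $\tau:E_D(\bbq)\to E[6]$ such that $\lambda_\fp(P-\tau(P))\geq\frac an\log p$ for all $P$, and $\tau(P)=O$ if $\lambda_\fp(P)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $\delta^2x(P)\in\bbz$. In (2) we have $0<a<n$, so the inertia group $I$ at $\fp$ acts on $\delta$ through a nontrivial character $\chi$. By \eqref{galois}, the reduction of $P$ is fixed by $[\chi(I)]$. It is therefore killed by $6$, since $1-[\zeta]$ divides $6$ for $\zeta\neq1$. Let $\tau(P)$ be the unique point of $E[6]$ with the same reduction. It is fixed by $I$ and by $[\chi(I)]$.

Thus $Q=P-\tau(P)$ lies in the formal group, and $\sigma Q=[\chi(\sigma)]Q$ for $\sigma\in I$. If $Q\neq O$, its parameter $t=-x(Q)/y(Q)$ has the property that $t/\delta$ is fixed by $I$. So $\ord_pt$ is a positive element of $\frac an+\bbz$, and $\lambda_\fp(Q)=(\ord_pt)\log p\geq\frac an\log p$.
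\end{proof}

\begin{lemma}\label{heights}
Let $|D|$ be large in terms of $A,B$. The torsion of $E_D(\bbq)$ is killed by $6$, and every non-torsion point satisfies $\hat h(P)\geq\frac1{200}\log|D|$ and $h(P)\geq2\lambda_\infty(P)$. If $P\in E_D(\bbz)$, then $h(P)\leq2\lambda_\infty(P)+\log|D|$.
\end{lemma}
\begin{proof}
If $6P\neq O$, then Lemma~\ref{local}(2) gives $36\hat h(P)=\hat h(6P)\geq\frac2n\log|D|-O_{A,B}(1)$. The statements involving $\lambda_\infty$ follow from the definition of $h$ and Lemma~\ref{local}(1).
\end{proof}

We also need a standard fact from linear algebra.

\begin{lemma}\label{matrix}
Let $M(a)=\sum M_{ij}a_ia_j$ be a positive definite real quadratic form with $M_{ij}=M_{ji}\leq0$ for $i\neq j$. Then $M$ is a sum of squares of linear forms of the shape $\alpha a_i-\beta a_j$ with $\alpha,\beta\geq0$.
\end{lemma}
\begin{proof}
Let $g$ be the unique minimizer of $M(a)-2\sum a_i$, so that $\sum_jM_{ij}g_j=1$ for all $i$. Replacing each $a_i$ by $|a_i|$ does not increase this function. Hence $g_i\geq0$ for all $i$, and then the equations force $g_i>0$. Comparing coefficients gives
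\[M(a)=\sum_{i<j}(-M_{ij})g_ig_j\Big(\frac{a_i}{g_i}-\frac{a_j}{g_j}\Big)^2+\sum_i\frac{a_i^2}{g_i}.\qedhere\]
\end{proof}

\section{Discrete Gaussians}\label{sec:gauss}

Let $\Lambda$ be a lattice in a Euclidean space and let $t>0$. For $W\subseteq\Lambda$ put
\[\Theta_t(W)=\sum_{w\in W}e^{-t|w|^2},\qquad\gamma_t(W)=\Theta_t(W)/\Theta_t(\Lambda).\]
Let $\xi,\xi'$ be independent with law $\gamma_t$, and write $\xi_\pm=\xi\pm\xi'$. For $\theta\in\Hom(\Lambda,\bbr/2\pi\bbz)$ put $\varphi(\theta)=\Ex e^{i\theta(\xi)}$. By Poisson summation, $\varphi$ is a periodic Gaussian function for the dual lattice. In particular $0<\varphi\leq1$.

\begin{theorem}\label{RS}
For all $\theta,\theta'$, we have $\varphi(\theta)^2\varphi(\theta')^2\leq\varphi(\theta+\theta')\varphi(\theta-\theta')$.
\end{theorem}
\begin{proof}
Apply \cite[Theorem~2.1]{RS17} to the dual lattice.
\end{proof}

For a continuous Gaussian, $\xi_+$ and $\xi_-$ would be independent. Part (3) below says that a subgroup of substantial mass makes this fail by a definite amount. Parts (1) and (2) are essentially in \cite{RS17}.

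\begin{lemma}\label{gauss}
Let $W$ be a subgroup of $\Lambda$.
\begin{enumerate}
\item Given their common class in $\Lambda/2\Lambda$, the vectors $\xi_+,\xi_-$ are independent and identically distributed.
\item $\gamma_t(W)$ is a nondecreasing function of $t$.
\item Let $Q$ be a positive semidefinite quadratic form vanishing on $W$. Then
\[\Ex\big[1_W(\xi_+)\big(2\Ex Q(\xi)-Q(\xi_-)\big)\big]\geq0.\]
If $\gamma_t(W)\geq p>0$, the left side is at least $c(p)\Ex Q(\xi)$, where $c(p)>0$ depends only on $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because $(\xi,\xi')\mapsto(\xi_+,\xi_-)$ is a bijection onto the pairs congruent modulo $2\Lambda$, and $|\xi_+|^2+|\xi_-|^2=2|\xi|^2+2|\xi'|^2$.

Let $\ell$ be a real linear form, let $\sigma^2=\Ex\ell(\xi)^2$, and let $\partial$ be the derivative in the direction $\ell$. Taking $\theta'=s\ell$ and $s\to0$ in Theorem~\ref{RS} gives
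\begin{equation}\label{hessian}
\sigma^2+\partial^2\log\varphi\geq0.
\end{equation}
Let $\Gamma$ be the compact group of all $\theta$ vanishing on $W$, with its Haar probability measure. Then $\int_\Gamma\varphi=\gamma_t(W)$. By \eqref{hessian} we have $-\partial^2\varphi\leq\sigma^2\varphi$, so
\[\Ex[1_W(\xi)\ell(\xi)^2]=-\int_\Gamma\partial^2\varphi\leq\sigma^2\gamma_t(W).\]
Summing over an orthonormal basis shows that $\frac d{dt}\gamma_t(W)\geq0$, which is (2).

For (3) we may assume $Q=\ell^2$. Then $\Gamma$ contains the line $\bbr\ell$, and the expectation equals
\begin{equation}\label{deficit}
\int_\Gamma\big(2\sigma^2\varphi^2+2\varphi\,\partial^2\varphi-2(\partial\varphi)^2\big)=2\int_\Gamma\varphi^2(\sigma^2+\partial^2\log\varphi).
\end{equation}
The integrand is nonnegative by \eqref{hessian}. Suppose $\gamma_t(W)\geq p$. The symmetric open set $\Gamma_1=\{\theta\in\Gamma:\varphi(\theta)>p/2\}$ contains $0$ and has measure at least $p/2$. Let $\Gamma_0$ be the open subgroup it generates. Each element of $\Gamma_0$ is a sum of at most $6/p$ elements of $\Gamma_1$, because the translates of $\Gamma_1$ by every third partial sum of a shortest representation are disjoint. Theorem~\ref{RS} gives $\varphi(\theta+\theta')\geq\varphi(\theta)^2\varphi(\theta')^2$, so $\varphi\geq c'$ on $\Gamma_0$ for some $c'=c'(p)>0$. Since $\Gamma_0$ contains $\bbr\ell$, the integral of $\partial^2\log\varphi$ over $\Gamma_0$ vanishes. Hence \eqref{deficit} is at least $pc'^2\sigma^2$.
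\end{proof}

\section{Bound for the number of height scales}\label{sec:scales}

In this section and the next, $D$ runs through a sequence with $|D|\to\infty$ and $\rank(E_D/\bbq)=r$. Points depend on $D$, and limits are taken along the sequence. The constants in $O(\cdot)$ and $\asymp$ may depend on anything except $D$.

\begin{proposition}\label{scales}
Suppose that $P_1,\dots,P_m\in E_D(\bbz)$ satisfy $\log|D|=o(h(P_1))$ and $h(P_i)=o(h(P_{i+1}))$ for $i<m$. Then $m\leq300(r+1)$.
\end{proposition}
\begin{proof}
Suppose $m>300(r+1)$. Choose $Q_i$ with $3Q_i=P_i$. The group $E_D(\bbq)$ has $r+2$ generators, so all $Q_i$ are defined over one field $F$ with $[F:\bbq]\leq6\cdot48\cdot9^{r+2}$. Fix an integer $x_0$ such that $f=1/(x-x_0)$ is regular on $E[3]$, and put $\beta_i=f(Q_i)$. Then $h(\beta_i)=h(P_i)/9+O(1)$, so $\lambda_\infty(P_i)=(9/2+o(1))h(\beta_i)$ by Lemma~\ref{heights}. Hence for each embedding $\sigma:F\to\bbc$ there is $\alpha_\sigma\in f(E[3])^m$ with
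\begin{equation}\label{approx}
|\sigma\beta_i-\alpha_{\sigma,i}|\leq e^{-4h(\beta_i)},\qquad1\leq i\leq m.
\end{equation}

Put $U=h(\beta_m)^2$ and $d_i=\lfloor U/h(\beta_i)\rfloor$, and measure the index of a polynomial with weights $1/d_i$. By Hoeffding's inequality, the proportion of tuples $0\leq j_i\leq d_i$ with $\sum j_i/d_i<m/3$ is at most $e^{-m/18}$. The points $\alpha_\sigma$ lie in a fixed finite set defined over a field of degree at most $48$, and $96[F:\bbq]e^{-m/18}\leq1$. So Siegel's lemma gives a nonzero $G\in\bbz[X_1,\dots,X_m]$, with partial degrees at most $d_i$ and coefficients of size $e^{O(d_1)}$, that has index at least $m/3$ at every $\alpha_\sigma$.

Since $d_{i+1}/d_i\to0$ and $d_1=o(\min_id_ih(\beta_i))$, Roth's lemma \cite[Lemma~6.3.7]{BG06} shows that the index of $G$ at $\beta=(\beta_i)$ tends to $0$. So some divided derivative $G_1$ of $G$ has $G_1(\beta)\neq0$ and has index at least $m/3-1$ at every $\alpha_\sigma$. By Taylor's formula and \eqref{approx},
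\[\log|\sigma G_1(\beta)|\leq-4(m/3-1)U+o(U)\]
for all $\sigma$. In the normalized product formula for $G_1(\beta)$, the finite places contribute at most $\sum d_ih(\beta_i)\leq mU$. Therefore $4(m/3-1)\leq m$, a contradiction.
\end{proof}

\section{From integral points to divisors}\label{sec:config}

Let $V$ be a smooth connected complex projective variety. Let $L$ be a finitely generated group of morphisms $V\to E$ whose constant elements are killed by $6$. Let $X\subseteq L$ be a nonempty finite generating set of nonconstant maps. Put $\rho=\rank L$ and $\cA=\Hom(L,E)$, which is the product of $E^\rho$ and a finite group. We call $(V,L,X)$ a \emph{configuration} if, under the evaluation map $V\to\cA$, the scheme-theoretic preimage of each $\tau\in\cA[6]$ is a Cartier divisor $R_\tau$, possibly zero. For $0\neq w\in L$ and $v\in X$, define
\[Z_w=w^*(O),\quad R=\sum_\tau R_\tau,\quad R_v=\sum_{\tau(v)=O}R_\tau,\quad N_v=Z_v-R_v,\quad N=\sum_{v\in X}N_v.\]
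The $R_\tau$ have disjoint supports, and each $N_v$ is effective. We let every coefficient of $Z_0$ be $\infty$. The equations $6w=O$ cut out the reduced scheme $\cA[6]$, so
\begin{equation}\label{Rmin}
R=\min_{w\in L}Z_{6w}.
\end{equation}
We call the configuration \emph{stable} if
\begin{equation}\label{stable}
|X\cap W|\leq e^{-\epsilon(\rho-\rank W)}|X|\quad\text{for every subgroup }W\subseteq L.
\end{equation}

\begin{proposition}\label{reduction}
Suppose that $P_1,\dots,P_m\in E_D(\bbz)$ are distinct non-torsion points with $\hat h(P_i)\asymp\hat h(P_1)$. Then there is a stable configuration $(V,L,X)$ such that:
\begin{enumerate}
\item $\rho\leq r$ and $m\leq(r+1)e^{\epsilon r}|X|$;
\item $V\to\cA$ is birational onto its image, and $N$ is not big;
\item if $\dim V=1$, then a subgroup $G\subseteq\mu_n$ acts on $V$, every $w\in L$ is $G$-equivariant, and $V/G$ has genus at most $1$.
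\end{enumerate}
\end{proposition}
\begin{proof}
Put $h_D=\hat h(P_1)$. Let $z_D:\bbz^m\to E_D(\bbq)$ send the basis vectors to the $P_i$. By a diagonal argument we may assume the following. The ratio $\log|D|/h_D$ converges. For every $w\in\bbz^m$, the equality $z_D(w)=O$ holds either for all large $|D|$ or for no large $|D|$, and the limits
\[q(w)=\lim\hat h(z_D(w))/h_D,\qquad\alpha(w)=\lim\lambda_\infty(z_D(w))/h_D\in[0,\infty]\]
exist. The relations that eventually hold form a finitely generated group. Let $L_0$ be the quotient of $\bbz^m$ by it, and let $X_0\subseteq L_0$ be the image of the basis. Then $|X_0|=m$, and $z_D$ factors through $L_0$ for large $|D|$. By Lemma~\ref{heights}, the torsion of $L_0$ is killed by $6$. We have $\alpha(w\pm w')\geq\min\{\alpha(w),\alpha(w')\}$, and $\alpha(kw)=\alpha(w)$ if $k\neq0$ and $\alpha(w)>0$.

We claim that $q$ has a positive lower bound on the non-torsion elements of $L_0$. If $\lim\log|D|/h_D>0$, this follows from Lemma~\ref{heights}. Otherwise the same lemma gives $\alpha=q/2>0$ on $X_0$, and then $q(w)\geq2\alpha(w)\geq2\min_{X_0}\alpha$. This proves the claim. As $q$ is a limit of positive semidefinite forms of rank at most $r$, the group $L_0$ modulo torsion embeds discretely in $\bbr^r$. So $\rank L_0\leq r$.

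Elements with distinct positive finite values of $\alpha$ are linearly independent. Hence $\alpha$ is constant on some subset of $X_0$ of size at least $m/(r+1)$. Among the nonempty subsets $X$ of this subset, choose one maximizing $|X|e^{-\epsilon\rank\langle X\rangle}$, and put $L=\langle X\rangle$. This gives (1) and \eqref{stable}.

Regard $z_D$ as a point of $\cA(\overline\bbq)$. Let $V_0$ be a minimal closed subset of $\cA_{\overline\bbq}$ containing $z_D$ for infinitely many $D$, and discard the other $D$. Then $V_0$ is irreducible, and each proper closed subset contains $z_D$ for only finitely many $D$. A nonzero $w\in L$ does not vanish on $V_0$. A non-torsion $w$ is nonconstant on $V_0$, because $q(w)>0$ and $h_D\to\infty$. Let $V$ be a resolution of the blow-up of $V_0$ along $V_0\cap\cA[6]$. Then $(V,L,X)$ is a stable configuration, and $z_D$ lifts uniquely to $V$ for large $|D|$.

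Let $v\in X$. The point $\tau$ is the scheme-theoretic intersection of the divisors $w=\tau(w)$ for $w\in X$. By the functoriality of local heights \cite{Sil87b}, a height $h_{N_v}(z_D)$ is therefore the normalized sum over all places of
\[\lambda_\fp(z_D(v))-\sum_{\tau(v)=O}\ \min_{w\in X}\lambda_\fp\big(z_D(w)-\tau(w)\big).\]
By Lemma~\ref{local}, this is at most $0$ if $\fp$ is finite and prime to $6\Delta$, and the places dividing $6\Delta$ contribute at most $O(1)$. At archimedean places it is at most $o(h_D)$, by the term $\tau=0$ and the constancy of $\alpha$ on $X$. Thus $h_N(z_D)\leq o(h_D)$. If $N$ were big, then $kN-Z_v$ would be linearly equivalent to an effective divisor for some $k\geq1$. Off its support we would have $h_{Z_v}\leq kh_N+O(1)$, which contradicts $h_{Z_v}(z_D)\asymp h_D$. This proves (2).

Finally let $\dim V=1$. Let $K$ be a number field containing $\mu_n$ over which $V_0$ is defined. We may assume that $G=\mathrm{Gal}(K(\delta)/K)\subseteq\mu_n$ is independent of $D$. By \eqref{galois}, the $G$-orbit of $z_D$ is its Galois orbit over $K$, so it lies in $V_0$. Hence $G$ preserves $V_0$ and acts on its normalization $V$, and $V/G$ has infinitely many $K$-points. Faltings' theorem \cite{Fal83} gives (3).
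\end{proof}

\section{Bound for curves}\label{sec:curves}

In this section, $(V,L,X)$ is a configuration from Proposition~\ref{reduction} with $\dim V=1$. All implied constants are absolute.

\begin{proposition}\label{curves}
We have $|X|\ll\rho^{O(1)}$.
\end{proposition}

Since $N$ is effective and not big, $N=0$. So $Z_v\leq R$ for $v\in X$. Put $\omega=dx/2y$ and $\omega_v=(6v)^*\omega$. Scale the $L^2$ norm on holomorphic forms so that $\|f^*\omega\|^2=\deg f/\deg R$ for maps $f:V\to E$. Using \eqref{Rmin}, we obtain
\begin{equation}\label{separated}
\|\omega_v\|\leq6,\qquad\|\omega_v-\omega_{v'}\|\geq1\quad\text{if }\omega_v\neq\omega_{v'}.
\end{equation}
The map $v\mapsto\omega_v$ is at most $36$ to one. So a packing argument handles bounded $\rho$, and we assume that $\rho$ is large.

Let $g=|G|$ and $T=V/G$. Let $\Sigma\subset T$ be the image of $\supp R$, and let $s=|\Sigma|$. The divisor $R$ is $G$-invariant. Its support contains the ramification points of $V\to T$, because every $w\in L$ sends them into $E[6]$. Also $\omega_v$ vanishes on $R-R_{\mathrm{red}}$. With $g_V$ the genus of $V$, the Riemann-Hurwitz formula now gives
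\[\deg R\leq2g_V-2+|\supp R|\leq gs.\]
Since $\rho\leq2g_V$, both $g_V$ and $s$ are large. The function $x^{-6}$ on $E$ is $G$-invariant, so $U_v=x^{-6}\circ(6v)$ is a function on $T$, of degree at most $432s$.

Choose a nonzero function $\vartheta$ on $V$ such that all $\vartheta\omega_v$ are $G$-invariant. Its divisor is the pullback of a $\bbq$-divisor on $T$ with fractional part $\sum_{a\in\Sigma}\theta_a(a)$, where $g\theta_a\in\bbz$ and $0\leq\theta_a\leq5/6$. The integer $d=\sum\theta_a$ is positive, since otherwise $V\to T$ would be unramified and $g_V\leq1$. As $T$ has genus at most $1$, we can multiply $\vartheta$ by a function on $T$ so that the $\bbq$-divisor becomes $\sum\theta_a(a)-d(\infty)$ for some point $\infty\in T$. Let $\eta$ be a rational $1$-form on $T$ with no zeros, and with no poles away from $\infty$. Put
\[\partial f=df/\eta,\qquad\psi_v=\vartheta\omega_v/\eta\in\bbc(T).\]
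The order of $\omega_v/\eta$ at any point of $T$ exceeds $-1$. Hence $\partial^j\psi_v$ has its only pole at $\infty$, of order at most $d+j\leq5s/6+j$.

\begin{lemma}\label{ode}
There are an absolute constant $k$ and a nonzero polynomial $F\in\bbc(T)[U,Y_0,\dots,Y_k]$ of degree $O(1)$ such that $F(U_v,\psi_v,\dots,\partial^k\psi_v)=0$ for all $v\in X$.
\end{lemma}
\begin{proof}
Let $a\in\Sigma\setminus\{\infty\}$, and let $t$ be the local coordinate at $a$ with $dt=\eta$. The map $6v$ sends the points above $a$ to $O$, and near such a point its elliptic logarithm is $u=\int_0^t\psi_v(t')\vartheta(t')^{-1}dt'$. Expanding $\psi_v(t')$ about $t$ gives
\[u=t^{1-\theta_a}\sum_{j\geq0}e_j(t)\,t^j\,\partial^j\psi_v(t),\]
where the $e_j\in\bbc[[t]]$ do not depend on $v$. Now $U_v$ is a fixed power series in $u^g$ with no constant term, and $g(1-\theta_a)$ is a positive integer. Therefore, for any $k\geq1$,
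\begin{equation}\label{hidden}
U_v\equiv\Phi_a(t,\psi_v,\dots,\partial^k\psi_v)\pmod{t^k},
\end{equation}
where $\Phi_a\in\bbc[Y_0,\dots,Y_k][[t]]$ does not depend on $v$. Every monomial $t^i\prod Y_j^{b_j}$ of $\Phi_a$ has $\sum jb_j\leq i$ and $b_0\leq6i$.

Let $m$ be large in terms of $k$. Put $\ell_k=\sum_{j=1}^k1/j$ and $W=1.05(k+1)m/\ell_k$. We seek $F$ with coefficients in $H^0(T,\lfloor ms/100\rfloor\infty)$, and with monomials $U^i\prod Y_j^{b_j}$ satisfying
\[i\leq\frac m{50000},\qquad b_0\leq\frac m{100},\qquad\sum_{j\geq1}b_j\leq1.1m,\qquad\sum_{j\geq1}jb_j\leq W.\]
The last inequality defines a simplex in $\bbr_{\geq0}^k$ of volume $W^k/k!^2$, on which $\sum_{j\geq1}b_j$ has mean $1.05m$. By Markov's inequality, the third inequality holds on at least $1/22$ of this simplex. So the space of such $F$ has dimension $\gg sm^3W^k/k!^2$ over $\bbc$.

For each $a\in\Sigma\setminus\{\infty\}$ we impose
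\begin{equation}\label{conditions}
F(\Phi_a+t^kY',Y_0,\dots,Y_k)\equiv0\pmod{t^m},
\end{equation}
where $Y'$ is a new variable. A monomial $t^iY'^e\prod Y_j^{b_j}$ with $i<m$ can occur on the left only if $e\leq m/k$, $b_0\leq7m$ and $\sum jb_j\leq W+m$. So the number of linear conditions is $\ll sm^3k^{-1}(W+m)^k/k!^2$. Since
\[k^{-1}(1+m/W)^k\leq k^{-1}e^{\ell_k/1.05}\ll k^{-1/21},\]
there is a nonzero solution $F$ for suitable absolute constants $k$ and $m$.

We may assume $s\geq60k$, so that $d+k\leq0.85s$. By \eqref{hidden} and \eqref{conditions}, the function $F(U_v,\psi_v,\dots,\partial^k\psi_v)$ has at least $m(s-1)$ zeros. Its number of poles is at most
\[\Big(0.01+\frac{432}{50000}+0.85\cdot1.11\Big)ms<0.97ms<m(s-1).\]
Hence it vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{curves}]
Order the variables as $U,Y_0,\dots,Y_k$. Starting from $F$, differentiate repeatedly with respect to the last variable that occurs, until a nonzero element of $\bbc(T)$ is reached. This gives a chain of $O(1)$ polynomials. Each $v\in X$ annihilates some member $F_1$ of the chain but not the next one. It suffices to count the $v$ belonging to one $F_1$. If $F_1$ involves only $U$, there are $O(1)$ of them.

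Otherwise let $Y_l$ be the last variable of $F_1$, and put
\[\mathbf p_v=(x_v,y_v,\psi_v,\dots,\partial^l\psi_v),\qquad(x_v,y_v)=(x,y)\circ(6v).\]
We have $\partial x_v=2y_v\psi_v/\vartheta$ and $\partial y_v=(3x_v^2+A)\psi_v/\vartheta$. Differentiating the equation $F_1=0$ expresses $\partial^{l+1}\psi_v$ rationally in $\mathbf p_v$. So $\partial\mathbf p_v$ is a fixed rational function of $\mathbf p_v$, of degree $O(1)$, with a common denominator $\Xi$ such that $\Xi(\mathbf p_v)\neq0$. By induction,
\[\partial^j\psi_v=\Xi_j(\mathbf p_v)/\Xi(\mathbf p_v)^{2j},\]
where $\Xi_j$ is a polynomial over $\bbc(V)$ of degree $O(j+1)$, independent of $v$.

Evaluate these identities at a general point $c\in V$. The $\psi_v$ span a complex space of dimension at most $\rho$, and its Wronskian does not vanish at $c$. So $\omega_v$ is a fixed linear function of the numbers $\partial^j\psi_v(c)$, $j<\rho$. Consequently, in a real orthonormal basis of the complex span of the $\omega_v$, the coordinates of $\omega_v$ are fixed real rational functions, of degree $O(\rho)$, of $\mathbf p_v(c)\in\bbr^{2l+6}$.

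By \eqref{separated}, $\omega_v$ is determined by comparing these coordinates with the multiples of $1/(2\rho)$ in $[-6,6]$. It is thus determined by the signs of $O(\rho^2)$ polynomials of degree $O(\rho)$ in $O(1)$ real variables. Any $a$ polynomials of degree at most $b$ in $e$ real variables have at most $O(ab)^e$ sign patterns \cite{War68,PR93}. This proves the proposition.
\end{proof}

\section{Reduction to a surface}\label{sec:surface}

In this section and the next, $(V,L,X)$ is a configuration from Proposition~\ref{reduction} with $\dim V\geq2$. All implied constants depend only on $\epsilon$. Put
\[H=\frac1{|X|}\sum_{v\in X}Z_v.\]

\begin{lemma}\label{cut}
The configuration pulls back, with the same group $L$, to a configuration on a smooth projective surface $S$ on which $H^2>0$ and
\[(\Pi\cdot N)^2\leq\tfrac12\,\Pi^2\,H^2\]
for some ample $\bbq$-divisor $\Pi$.
\end{lemma}
\begin{proof}
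Let $m=\dim V$. Since $X$ generates $L$, the divisor $H$ is nef and big. For rational $s>0$ the divisor $N+sH$ is big, and its volume tends to $\vol(N)=0$ as $s\to0$. We use Fujita approximation and the orthogonality estimate of \cite{BDPP13}; see \cite[Section~11.4]{Laz04}. They show that, on a smooth modification of $V$, we can write $N+sH\equiv\Pi+F$ with $\Pi$ ample and $F$ effective, with $\Pi^m$ arbitrarily close to $\vol(N+sH)$, and with $\Pi^{m-1}\cdot F$ arbitrarily small. So we may assume $\Pi^{m-1}\cdot N\leq2\Pi^m$. The Khovanskii-Teissier inequality gives $\Pi^{m-2}\cdot H^2\geq(\Pi^m)^{1-2/m}(H^m)^{2/m}$. Hence
\[\frac{(\Pi^{m-1}\cdot N)^2}{\Pi^m\,(\Pi^{m-2}\cdot H^2)}\leq4\Big(\frac{\Pi^m}{H^m}\Big)^{2/m}\leq\frac12\]
for small $s$. Let $S$ be a general complete intersection of $m-2$ divisors in a very ample multiple of $\Pi$. Nonconstant maps to $E$ remain nonconstant on $S$, and the divisors $Z_w$, $R_\tau$, $N_v$ are compatible with pullback.
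\end{proof}

From now on we work on $S$, and we rescale the intersection form so that $H^2=1$. By the Hodge index theorem,
\begin{equation}\label{small}
a^2\leq(\Pi\cdot a)^2/\Pi^2\leq\tfrac12\qquad\text{for real divisors }0\leq a\leq N.
\end{equation}
By the same theorem, $\|a\|^2=2(a\cdot H)^2-a^2$ defines a Euclidean norm on numerical classes, and $|a\cdot a'|\leq\|a\|\|a'\|$.

Let $\Lambda=L/L_{\mathrm{tors}}$. For $w\in\Lambda$ the map $6w$ is well defined. We often regard elements of $X$ as elements of $\Lambda$; this is at most $36$ to one. The numerical class of $Z_w$, taken to be $0$ for $w=0$, is a quadratic function on $\Lambda$. We extend it to $\Lambda_\bbr=\Lambda\otimes\bbr$. Each $Z_w$ is nef and $Z_w^2=0$. Polarizing this identity gives
\begin{equation}\label{quartic}
Z_{w+w'}\cdot Z_{w-w'}=4Z_w\cdot Z_{w'}.
\end{equation}
Put $b(w)=H\cdot Z_w$, so that $\|Z_w\|=\sqrt2\,b(w)$.

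For an irreducible curve $Y\subset S$, write $\nu_Y(a)$ for the coefficient of $Y$ in $a$, and put $\nu_Y(w)=\nu_Y(Z_w)$ and $Q_Y(w)=Y\cdot Z_w$. For $s>0$, the set $\{w\in L:\nu_Y(w)\geq s\}$ is a subgroup, and the positive semidefinite form $Q_Y$ vanishes on it. For a nonzero subgroup $W\subseteq\Lambda$ put
\[R_W=\min_{w\in W}Z_{6w}.\]
Then $R_W\geq R_\Lambda=R$, and $Y\cdot Z_w=0$ for every component $Y$ of $R_W$ and every $w\in W$.

\begin{lemma}\label{base}
Let $\mu$ be a finitely supported probability measure on $W$ that gives mass at most $e^{-\epsilon/4}$ to every subgroup of smaller rank. Put $H_\mu=\Ex_\mu Z_v$. Then $c_1H_\mu-R_W$ is nef, where $c_1=36/(1-e^{-\epsilon/4})$, and
\[36c_1\,H_\mu\cdot Z_w\geq-R_W^2\qquad\text{for }0\neq w\in W.\]
\end{lemma}
\begin{proof}
Let $Y$ be an irreducible curve with $R_W\cdot Y>0$. The set $W_Y$ of $w\in W$ with $\nu_Y(6w)>\nu_Y(R_W)$ is a proper subgroup. We check that it has smaller rank. If $\nu_Y(R_W)>0$, then $\nu_Y(6kw)=\nu_Y(6w)$ for $k\neq0$, so $W/W_Y$ is torsion-free. If $\nu_Y(R_W)=0$ and $W_Y$ had finite index, then every $6w$ with $w\in W$ would be constant on $Y$. Since $Y$ meets $R_W$, each constant would be $O$, and this contradicts $\nu_Y(R_W)=0$.

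For $w\in W\setminus W_Y$, the effective divisor $Z_{6w}-R_W$ does not contain $Y$, so $36Q_Y(w)\geq R_W\cdot Y$. Averaging over $\mu$ proves that $c_1H_\mu-R_W$ is nef. Intersecting it with $Z_{6w}-R_W$ gives the inequality.
\end{proof}

\begin{lemma}\label{bounded}
We have $\frac12\leq-R^2\ll1$, and $b(w)\gg1$ for $0\neq w\in\Lambda$. For $v\in X$ we have $-N_v^2\ll1$ and $b(v)\ll1$.
\end{lemma}
\begin{proof}
By \eqref{stable}, Lemma~\ref{base} applies to $W=\Lambda$ and the uniform measure on $X$. So $c_1H-R$ is nef, and $-R^2\leq c_1^2$. Let $\bar R$ and $\bar N=H-\bar R$ be the averages of $R_v$ and $N_v$ over $X$. The $R_\tau$ are disjoint and orthogonal to $H$, so each of $R_v^2$, $\bar R^2$ and $R_v\cdot\bar R$ lies between $R^2$ and $0$. Hence
\[N_v^2\geq R^2,\qquad\bar N^2\geq1+R^2,\qquad N_v\cdot\bar N\geq b(v)+R^2.\]
Now \eqref{small} for $a=\bar N$ gives $-R^2\geq\frac12$, and for $a=(N_v+\bar N)/2$ it gives $b(v)\ll1$. The lower bound for $b(w)$ follows from Lemma~\ref{base}.
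\end{proof}

We next write intersection numbers with divisors supported on $N$ as sums of terms that involve two components at a time.

\begin{lemma}\label{edges}
There are finitely many linear forms $\nabla_e$ on real divisors, each of the shape $\alpha\nu_Y-\beta\nu_{Y'}$ with $\alpha,\beta\geq0$, and quadratic forms $u_e$ and $u_0$ on $\Lambda_\bbr$, such that
\begin{equation}\label{represent}
a\cdot Z_w=\sum_e(\nabla_ea)\,u_e(w)+(a\cdot H)\,u_0(w)
\end{equation}
for all $a$ supported on $N$. Moreover,
\[\sum_eu_e(w)^2\leq2b(w)^2,\qquad|u_0(w)|\leq2b(w),\qquad\sum_e(\nabla_eN_v)^2\ll1\quad(v\in X).\]
\end{lemma}
\begin{proof}
For $a$ supported on $N$, put
\[M(a)=-a^2+2M_0(a),\qquad M_0(a)=\frac{\Pi\cdot N}{\Pi^2}\sum_{Y\subseteq N}\frac{\Pi\cdot Y}{\nu_Y(N)}\nu_Y(a)^2.\]
The Hodge index theorem and the Cauchy-Schwarz inequality give $a^2\leq(\Pi\cdot a)^2/\Pi^2\leq M_0(a)$. So $M$ is positive definite. Its off-diagonal entries are $-Y\cdot Y'\leq0$, so Lemma~\ref{matrix} gives $M(a)=\sum_e(\nabla_ea)^2$. Since $M_0(N_v)\leq M_0(N)\leq\frac12$, Lemma~\ref{bounded} gives $M(N_v)\ll1$.

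Give the space of such $a$ the Euclidean norm with square $M(a)+2(a\cdot H)^2$, which is at least $\|a\|^2$. The functional $a\mapsto a\cdot Z_w$ has norm at most $\sqrt2\,b(w)$. The vector $a_w$ representing it depends quadratically on $w$. Take $u_e(w)=\nabla_ea_w$ and $u_0(w)=2a_w\cdot H$.
\end{proof}

We will pass to a subgroup of $\Lambda$ in the next section. The following lemma keeps the lower bound of Lemma~\ref{base} from degenerating when we do so.

\begin{lemma}\label{X1}
There is a subset $X_1\subseteq X$ with $|X_1|\gg|X|/\rho$ such that:
\begin{enumerate}
\item $u_0$ varies by at most $1/\rho$ on $X_1$;
\item $-R_W^2\gg1$ for every subgroup $W\subseteq\Lambda$ that has rank $>\rho/2$ and meets $X_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\eta>0$ be small in terms of $\epsilon$. Call $W$ \emph{thin} if $\rank W>\rho/2$ and $-R_W^2\leq\eta$. Suppose that $W$ and $W'$ are thin, and choose $0\neq w\in W\cap W'$. The classes $R,R_W,R_{W'}$ are orthogonal to the nonzero isotropic class $Z_w$. So the intersection form is negative semidefinite on their span, and
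\[|R\cdot R_W|\ll\sqrt\eta,\qquad|R_W\cdot R_{W'}|\leq\eta.\]
From $(c_1H-R)\cdot(R_W-R)\geq0$ and $-R^2\geq\frac12$, we obtain $H\cdot R_W\gg1$. The classes $F_W=R_W/(H\cdot R_W)$ therefore satisfy $\|F_W\|\ll1$ and $\|F_W-F_{W'}\|\ll\sqrt\eta$.

Fix a thin $W'$, if there is one. The function $v\mapsto Z_v\cdot F_{W'}$ is $\ll1$ on $X$ and has mean $1$. So it is at least $\frac12$ on a subset of size $\gg|X|$. But if $v$ lies in a thin $W$, then
\[Z_v\cdot F_{W'}=Z_v\cdot(F_{W'}-F_W)\ll\sqrt\eta.\]
Thus, for small $\eta$, there are $\gg|X|$ elements of $X$ that lie in no thin subgroup. Since $|u_0|\ll1$ on $X$, the pigeonhole principle gives a subset of them satisfying (1).
\end{proof}

\section{Bound in higher dimension}\label{sec:higher}

In this section we prove the following bound.

\begin{proposition}\label{higher}
We have $|X|\ll e^{2\epsilon\rho}$.
\end{proposition}

Give $\Lambda_\bbr$ the Euclidean norm $|w|^2=\rho\,b(w)$. By Lemma~\ref{bounded} and a packing argument, for $j\geq1$ there are at most $O(j)^{\rho/2}$ vectors $w\in\Lambda$ with $|w|^2\leq j\rho$. This proves the proposition for bounded $\rho$, so we assume that $\rho$ is large in terms of $\epsilon$. It also shows that $\log\Theta_t(\Lambda)\ll_t\rho$ for every $t>0$. Fix $t>0$ and then $\kappa>0$, both depending only on $\epsilon$, such that
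\begin{equation}\label{parameters}
2t|v|^2\leq\epsilon\rho\quad\text{and}\quad\kappa|v|^2+\kappa\log\Theta_t(\Lambda)\leq\epsilon\rho/10\qquad(v\in X).
\end{equation}

We first construct a measure on $X_1$ that behaves well with respect to both subgroups and quadratic forms.

\begin{lemma}\label{measure}
There are a subgroup $\Lambda'\subseteq\Lambda$ and a probability measure $\mu$ on $X_1\cap\Lambda'$ such that:
\begin{enumerate}
\item $\mu(\{v\})\leq e^{0.4\epsilon\rho}/|X|$ for every $v\in X_1\cap\Lambda'$;
\item $H_\mu\cdot Z_w\geq c_2$ for $0\neq w\in\Lambda'$, where $H_\mu=\Ex_\mu Z_v$ and $c_2=c_2(\epsilon)>0$;
\item $\Theta_t(W)/\Theta_t(\Lambda')\geq\mu(W)^{1/\kappa}$ for every subgroup $W\subseteq\Lambda'$;
\item $\sum_e\big(\Ex_\mu(u_e-\Ex_\mu u_e)^4\big)^{1/2}\ll1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a subgroup $W\subseteq\Lambda$ and a positive definite symmetric operator $\mathsf S$ on $\Lambda_\bbr$, put
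\[\Psi(W,\mathsf S)=e^{-\frac\epsilon4\rank W}\,\Theta_t(W)^{-\kappa}\,\big(e^{\rho-\tr\mathsf S}\det\mathsf S\big)^\kappa\sum_{v\in X_1\cap W}e^{-\kappa\langle\mathsf Sv,v\rangle}.\]
Each of the first three factors is at most $1$, and the third tends to $0$ as $\mathsf S$ leaves compact sets. Replacing $W$ by the group generated by $X_1\cap W$ does not decrease $\Psi$. So $\Psi$ attains its maximum, say at $(\Lambda',\mathsf S)$. Let $\mu$ be proportional to $e^{-\kappa\langle\mathsf Sv,v\rangle}$ on $X_1\cap\Lambda'$. By \eqref{parameters},
\[\sum_{v\in X_1\cap\Lambda'}e^{-\kappa\langle\mathsf Sv,v\rangle}\geq\Psi(\Lambda,\mathsf I)\geq e^{-0.35\epsilon\rho}|X_1|\geq e^{-0.4\epsilon\rho}|X|.\]
This proves (1). Together with \eqref{stable}, it also shows that $\rank\Lambda'\geq0.6\rho$.

For $W\subseteq\Lambda'$, the inequality $\Psi(W,\mathsf S)\leq\Psi(\Lambda',\mathsf S)$ reads
\[\mu(W)\leq e^{-\frac\epsilon4(\rank\Lambda'-\rank W)}\big(\Theta_t(W)/\Theta_t(\Lambda')\big)^\kappa.\]
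This proves (3). It also lets us apply Lemma~\ref{base}, which gives (2) by Lemma~\ref{X1}(2).

For a quadratic form $u(w)=\langle\mathsf Tw,w\rangle$ with $\mathsf T$ symmetric, let $\|u\|_*$ be the Hilbert-Schmidt norm of $\mathsf S^{-1/2}\mathsf T\mathsf S^{-1/2}$. If $\|u\|_*\leq\frac12$, then $\Psi(\Lambda',\mathsf S+\mathsf T)\leq\Psi(\Lambda',\mathsf S)$ gives
\[\kappa^{-1}\log\Ex_\mu e^{-\kappa u}\leq\tr\mathsf T-\log\det(\mathsf I+\mathsf S^{-1}\mathsf T)\leq\tr\mathsf T-\tr(\mathsf S^{-1}\mathsf T)+\|u\|_*^2.\]
Applying this to small multiples of $\pm u$ shows that $\Ex_\mu u=\tr(\mathsf S^{-1}\mathsf T)-\tr\mathsf T$. Hence $\Ex_\mu e^{\pm\kappa(u-\Ex_\mu u)}\leq e^{\kappa/4}$ when $\|u\|_*\leq\frac12$. By homogeneity, $\Ex_\mu(u-\Ex_\mu u)^4\ll\|u\|_*^4$ for every $u$.

Let $\mathbf g$ be a centered continuous Gaussian vector with covariance $\mathsf S^{-1}$. Then $\Var u(\mathbf g)=2\|u\|_*^2$, and the formula for $\Ex_\mu u$ gives $\Ex b(\mathbf g)=1+\Ex_\mu b\ll1$. By Lemma~\ref{edges},
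\[\sum_e\|u_e\|_*^2\leq\frac12\sum_e\Ex u_e(\mathbf g)^2\leq\Ex b(\mathbf g)^2\leq3\big(\Ex b(\mathbf g)\big)^2\ll1.\]
This proves (4).
\end{proof}

Let $K$ be a positive integer. For each irreducible curve $Y$, let $j_Y$ be the largest integer $j$ with $\mu\{v:\nu_Y(v)\geq j\}\geq1/(2K)$, and put $J=\sum j_YY$. We split each fiber $Z_v$ into a common part and a rare part, and define
\[b_{com}(w)=\Ex_\mu[\min\{Z_v,J\}]\cdot Z_w,\qquad b_{rare}(w)=\Ex_\mu[(Z_v-J)_+]\cdot Z_w.\]
These are positive semidefinite quadratic forms with sum $H_\mu\cdot Z_w$. The next two lemmas show that each is small, but for two different measures.

\begin{lemma}\label{rare}
We have $\Ex_\mu b_{rare}\ll K^{-1/4}+\rho^{-1}$.
\end{lemma}
\begin{proof}
Let $v_0,\dots,v_K$ be independent with law $\mu$, and put
\[a_i=\big(N_{v_i}-\max_{j\neq i}N_{v_j}\big)_+.\]
Fix a curve $Y$ not contained in $R$. With probability at least $\frac12$ we have $\nu_Y(v_j)\leq j_Y$ for all $j\geq1$, and then $\nu_Y(a_0)\geq(\nu_Y(v_0)-j_Y)_+$. This event is independent of $v_0$. Components of $R$ are orthogonal to $H_\mu$. Therefore
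\begin{equation}\label{rare1}
\Ex_\mu b_{rare}\leq2\,\Ex[a_0\cdot H_\mu]=\frac2{K+1}\sum_i\Ex[a_i\cdot H_\mu].
\end{equation}

Write $\tilde u_e=u_e-\Ex_\mu u_e$. Since $0\leq a_i\leq Z_{v_i}$, we have $a_i\cdot Z_{v_i}=0$ and $0\leq a_i\cdot H\ll1$. So \eqref{represent} and Lemma~\ref{X1}(1) give
\[a_i\cdot H_\mu=a_i\cdot(H_\mu-Z_{v_i})=-\sum_e(\nabla_ea_i)\,\tilde u_e(v_i)+O(\rho^{-1}).\]
The functions $(s_i-\max_{j\neq i}s_j)_+$ on $\bbr^{K+1}$ are positively homogeneous and $2$-Lipschitz for the maximum norm, and at each point at most one of them is nonzero. In view of the shape of $\nabla_e$, this implies
\[\sum_i|\nabla_ea_i|\leq4\max_j|\nabla_eN_{v_j}|.\]
By Lemma~\ref{edges}, $\sum_e\max_j(\nabla_eN_{v_j})^2\ll K$. By Lemma~\ref{measure}(4),
\[\sum_e\Ex\max_i\tilde u_e(v_i)^2\leq\sum_e\big((K+1)\Ex_\mu\tilde u_e^4\big)^{1/2}\ll K^{1/2}.\]
The Cauchy-Schwarz inequality now gives $\sum_i\Ex[a_i\cdot H_\mu]\ll K^{3/4}+K/\rho$. We conclude by \eqref{rare1}.
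\end{proof}

Fix $K$, depending only on $\epsilon$, such that for large $\rho$ we have
\begin{equation}\label{rare2}
\Ex_\mu b_{rare}\leq c_2/20.
\end{equation}

\begin{lemma}\label{common}
There is $t'\in[t,2t]$ such that the discrete Gaussian $\gamma=\gamma_{t'}$ on $\Lambda'$ satisfies $\Ex_\gamma b_{com}\ll\rho^{-1/2}$.
\end{lemma}
\begin{proof}
We use the notation of Section~\ref{sec:gauss} for the lattice $\Lambda'$. By Jensen's inequality, $\Ex_{\gamma_t}|\xi|^2\leq\frac2t\log\Theta_{t/2}(\Lambda)\ll\rho$. The derivative of $\Ex_{\gamma_{t'}}|\xi|^2$ with respect to $t'$ is $-\Var_{\gamma_{t'}}|\xi|^2$. So we can choose $t'\in[t,2t]$ with
\begin{equation}\label{variance}
\Ex b(\xi)\ll1,\qquad\Var b(\xi)\ll\rho^{-1}.
\end{equation}
Let $\bar Z$ be the class $\Ex Z_\xi$, and let $a$ be the random divisor $\min\{Z_{6\xi_+},H_\mu\}$. We estimate
\[I=\Ex\big[a\cdot(2\bar Z-Z_{\xi_-})\big]\]
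in two ways.

For $s>0$ let $W_{Y,s}$ be the subgroup $\{w\in\Lambda':\nu_Y(6w)\geq s\}$. Expanding $a$ into components gives
\[I=\sum_Y\int_0^{\nu_Y(H_\mu)}\Ex\big[1_{W_{Y,s}}(\xi_+)\big(2\Ex Q_Y(\xi)-Q_Y(\xi_-)\big)\big]\,ds.\]
The form $Q_Y$ vanishes on $W_{Y,s}$, so every integrand is nonnegative by Lemma~\ref{gauss}(3). If $s\leq j_Y$, then $\mu(W_{Y,s})\geq1/(2K)$. By Lemma~\ref{measure}(3) and Lemma~\ref{gauss}(2), it follows that $\gamma(W_{Y,s})\geq(2K)^{-1/\kappa}$. Using Lemma~\ref{gauss}(3) again, we obtain
\begin{equation}\label{lower}
I\gg\sum_Y\min\{j_Y,\nu_Y(H_\mu)\}\,\Ex Q_Y(\xi)\geq\Ex_\gamma b_{com}.
\end{equation}

For the upper bound, note first that $0\leq a\cdot H\leq H_\mu\cdot H\ll1$. If $\xi_+\neq0$, the effective divisors $Z_{6\xi_+}-a$ and $H_\mu-a$ have no common component, so their product is nonnegative. As $Z_{6\xi_+}$ and $H_\mu$ are nef, this gives
\[-a^2\leq Z_{6\xi_+}\cdot H_\mu\ll b(\xi_+).\]
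If $\xi_+=0$, then $a=H_\mu$ and $a^2\geq0$. Hence $\Ex\|a\|^2\ll1$.

Let $Z'$ be the conditional expectation of the class $Z_{\xi_-}$ given $\xi_-$ modulo $2\Lambda'$. Then $\Ex Z'=2\bar Z$. By Lemma~\ref{gauss}(1) we have $I=\Ex[a\cdot(2\bar Z-Z')]$, and by the same lemma and \eqref{quartic},
\[\Ex[Z'\cdot Z']=\Ex[Z_{\xi_+}\cdot Z_{\xi_-}]=4\bar Z^2.\]
Thus the self-intersection of $Z'-2\bar Z$ has mean zero. From the definition of the norm,
\[\Ex\|Z'-2\bar Z\|^2=2\Var(Z'\cdot H)=2\big(\Ex[b(\xi_+)b(\xi_-)]-4(\Ex b(\xi))^2\big)\leq4\Var b(\xi),\]
where we used $b(\xi_+)b(\xi_-)\leq(b(\xi)+b(\xi'))^2$. By \eqref{variance} and the Cauchy-Schwarz inequality, $I\ll\rho^{-1/2}$. Together with \eqref{lower}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{higher}]
Put
\[X_2=\{v\in X_1\cap\Lambda':b_{rare}(v)\leq c_2/10\},\qquad\mathcal B=\{w\in\Lambda':b_{com}(w)\leq c_2/10\}.\]
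By \eqref{rare2} and Lemma~\ref{common}, we have $\mu(X_2)\geq\frac12$ and $\gamma(\mathcal B)\geq\frac12$. Suppose that $v,v'\in X_2$ are distinct in $\Lambda$. Then $b_{rare}(v-v')\leq0.4c_2$, so $b_{com}(v-v')\geq0.6c_2$ by Lemma~\ref{measure}(2). As $b_{com}\leq0.4c_2$ on $\mathcal B-\mathcal B$, the sets $v+\mathcal B$ and $v'+\mathcal B$ are disjoint.

Since $\mathcal B=-\mathcal B$, \eqref{parameters} gives
\[\gamma(v+\mathcal B)=e^{-t'|v|^2}\sum_{w\in\mathcal B}\gamma(\{w\})\cosh\big(2t'\langle v,w\rangle\big)\geq\tfrac12e^{-\epsilon\rho}.\]
Hence $|X_2|\leq72e^{\epsilon\rho}$. On the other hand, $|X_2|\geq\frac12e^{-0.4\epsilon\rho}|X|$ by Lemma~\ref{measure}(1). Therefore $|X|\leq144e^{1.4\epsilon\rho}$.
\end{proof}

\section{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that infinitely many twists $E_D$ of rank $r$ have at least $m$ non-torsion integral points. On each, choose $m$ such points $P_1,\dots,P_m$, in order of increasing canonical height. Pass to a sequence of $D$ along which every ratio $\hat h(P_{i+1})/\hat h(P_i)$ converges in $[1,\infty]$. The infinite limits cut $\{1,\dots,m\}$ into blocks.

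By Lemma~\ref{heights}, we have $\log|D|=o(h(P_i))$ for $i$ outside the first block. So Proposition~\ref{scales} shows that there are at most $300(r+1)+1$ blocks. Apply Proposition~\ref{reduction} to each block, followed by Proposition~\ref{curves} or Proposition~\ref{higher}. This shows that each block has $\ll_\epsilon(r+1)e^{3\epsilon r}$ elements. Hence $m\leq C'e^{4\epsilon r}$, where $C'$ depends only on $\epsilon$.

By Lemma~\ref{heights}, $E_D(\bbq)$ has at most $36$ torsion points when $|D|$ is large. So all but finitely many twists of rank $r$ satisfy $|E_D(\bbz)|\leq36+C'e^{4\epsilon r}$. Since $\epsilon$ was arbitrary, the theorem follows.
\end{proof}

\end{document}
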